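# Integral self-pairing and localization at odd primes for tangle and sutured Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petkova and Vértesi proved over $\mathbb F_2$ that the Hochschild homology of the tangle Floer bimodule is the link Floer homology of the closure of the tangle together with its axis. We prove this over $\mathbb Z$, equivariantly for all tensor powers. We then show that, for every odd prime $p$, the Tate cohomology of the $p$-fold self-pairing recovers the original self-pairing. This localization holds for every regular $\mathbb Z/p$-cover of a balanced sutured manifold. It gives rank inequalities for the knot Floer homology of cyclic branched covers and of symmetric knots that were previously known only for $p=2$.

## 1. Introduction

### Previous results

Let $\mathcal T$ be a closable strongly marked tangle, with surgered closure $(Y_0,T_0)$ as in [PV2]. For a tangle in $\mathbb R^2\times I$, this is the closure together with its axis in $S^3$. Following [LOT2, Theorem 14], Petkova and Vértesi [PV2] proved that
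$$HH(\widetilde{CT}(\mathcal T))\cong\widetilde{HFL}(Y_0,T_0;\mathbb F_2).$$
The surgered closure $(Y_0^n,T_0^n)$ of $\mathcal T^n$ is the $n$-fold cyclic cover branched along the axis. One would like to have the theorem with signs, and to relate the self-pairings for different $n$. The following is known.

* **Signs.** There are sign assignments for closed nice diagrams [OSS] and for bordered diagrams with torus boundary [KP]. Abouzaid and Manolescu [AM] define canonical orientations in the holomorphic theory.
* **The prime 2.** Lipshitz and Treumann [LT] relate the Hochschild homology of a bimodule to that of its tensor square, under a formality hypothesis on the algebra; see also [Law]. Rank inequalities hold for double branched covers [H1, Lar], double covers induced from $\mathbb Z$-covers [LT, Lar], 2-periodic knots [H2, HLS, B] and freely 2-periodic knots [BP].
* **Odd primes.** Lidman and Manolescu [LM] treat unbranched covers between closed rational homology spheres. Bao, Lawson and Mak [BLM] prove a Smith inequality for Lagrangian Floer homology, assuming a stable normal trivialization, and apply it to symplectic Khovanov homology. They expect odd-prime analogues of [H1, H2] and leave them open.

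### New results

Complexes are $\mathbb Z/2$-graded unless stated otherwise, and we use the Koszul sign rule. Sutured Floer homology $SFH$ carries the canonical signs of [AM], which come from Lie group Pin structures on the Heegaard tori. It is a topological invariant [AM, Theorem 1.2]. Knot and link Floer homology mean $SFH$ of the exterior, with one meridional suture for each basepoint. We write $\mathbb T$ for Tate cohomology of $\mathbb Z/p$, recalled in §5.1.

**Theorem A.** Let $\mathcal H$ be a nice diagram for a closable strongly marked tangle. There are a dg ring $\mathcal A$ and a dg bimodule $\mathcal C$, both free over $\mathbb Z$, which reduce mod 2 to the tangle algebra and to the dg bimodule associated with $\widetilde{CT}(\mathcal H)$. Let $CC_n$ be the cyclic bar complex on $n$ copies of $\mathcal C$, with $\mathbb Z/n$ acting by rotation.

1. For every $n\ge1$, $CC_n$ is equivariantly quasi-isomorphic to an integral link Floer complex of $(Y_0^n,T_0^n)$. In particular,
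$$HH(\mathcal A;\mathcal C^{\otimes^L_{\mathcal A}n})\cong\widetilde{HFL}(Y_0^n,T_0^n;\mathbb Z).$$
2. For every odd prime $p$,
$$\mathbb T(CC_p\otimes\mathbb F_p)\cong\widetilde{HFL}(Y_0,T_0;\mathbb F_p)\otimes\mathbb T(\mathbb F_p).$$

The basepoints are those of the $n$ copies of $\mathcal H$, together with four on the axis. The theorem of [PV2] is the mod 2 reduction of part 1 for $n=1$. Part 2 holds much more generally.

**Theorem B.** Let $p$ be an odd prime. Let $\pi:(\widetilde M,\widetilde\gamma)\to(M,\gamma)$ be a regular cover of a balanced sutured manifold, with deck group a finite $p$-group. For every relative $\mathrm{Spin}^c$ structure $\widetilde{\mathfrak s}$,
$$\dim SFH(\widetilde M,\widetilde\gamma,\widetilde{\mathfrak s};\mathbb F_p)\ \ge\sum_{\pi^*\mathfrak s=\widetilde{\mathfrak s}}\dim SFH(M,\gamma,\mathfrak s;\mathbb F_p).$$
If the deck group is $\mathbb Z/p$, there is an equivariant nice diagram $\widetilde H$ such that, for each invariant $\widetilde{\mathfrak s}$,
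$$\mathbb T\big(CF(\widetilde H,\widetilde{\mathfrak s};\mathbb F_p)\big)\cong\bigoplus_{\pi^*\mathfrak s=\widetilde{\mathfrak s}}SFH(M,\gamma,\mathfrak s;\mathbb F_p)\otimes\mathbb T(\mathbb F_p).$$

There is no hypothesis on homology or on $\mathrm{Spin}^c$ structures, and the cover need not come from a $\mathbb Z$-cover.

**Corollary C.** Let $q$ be a power of an odd prime $p$, and use $\mathbb F_p$ coefficients.

1. Let $K\subset Y$ be a knot with a Seifert surface, and let $\widetilde K$ be its preimage in the associated $q$-fold cyclic branched cover $\Sigma_q$. In every Alexander grading $j$,
$$\dim\widehat{HFK}(\Sigma_q,\widetilde K,j)\ge\dim\widehat{HFK}(Y,K,j).$$
2. Let $\widetilde L\subset S^3$ be the union of a $q$-periodic link and its axis, with quotient $L$. Then $\dim\widetilde{HFL}(\widetilde L)\ge\dim\widehat{HFL}(L)$, where the sutures upstairs are the preimages of those downstairs.
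3. Let $\widetilde K\subset S^3$ be a freely $q$-periodic knot with quotient $K\subset Y$. Then $2^{q-1}\dim\widehat{HFK}(S^3,\widetilde K)\ge\dim\widehat{HFK}(Y,K)$.

Our localization argument does not apply to $p=2$. We neither prove nor use that the integral bimodule itself is independent of the diagram.

We first give a formula for the canonical signs in terms of Clifford multiplication and extend it to bordered diagrams. Spin extensions were used for grid diagrams by Gallais [G]. As in [LT], localization then reduces to the survival of a unit in a universal complex. We replace that complex by one which does not depend on how the $\alpha$-arcs are connected. The new complex has an extra symmetry, which forces the unit to survive.

## 2. The canonical signs in a nice diagram

Use the Clifford algebra of $\mathbb R^N$ with $v^2=|v|^2$. An element $g\in\mathrm{Pin}(N)$ has a parity $|g|$ and covers some $\bar g\in O(N)$. A unit vector $v$ covers the reflection $r_v$ in $v^\perp$, and
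$$gv=(-1)^{|g|}\,\bar g(v)\,g.\tag{1}$$
Elements supported on orthogonal subspaces supercommute. A symbol $(\,\cdot\,,g)$ will always have parity $|g|$ and satisfy $(\,\cdot\,,-g)=-(\,\cdot\,,g)$.

A balanced sutured diagram $H=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is *nice* if every region missing $\partial\Sigma$ is a bigon or a quadrilateral. Nice diagrams are admissible, by the argument of [LMW]. Indeed, a nonzero nonnegative periodic domain contains all the regions along one side of some curve. These regions would form a component of $\Sigma\setminus\boldsymbol\alpha$ or $\Sigma\setminus\boldsymbol\beta$ missing $\partial\Sigma$.

Order and orient the $N$ curves of each family. A generator $\mathbf x$ determines a signed permutation matrix $P_{\mathbf x}$. It sends $\beta_j$ to $\pm\alpha_i$ when $\mathbf x$ has a point of that sign on $\alpha_i\cap\beta_j$.

Let $\phi$ be an empty embedded bigon or rectangle from $\mathbf x$ to $\mathbf y$. Direct each $\alpha$-side from its initial to its terminal corner. This gives a signed basis vector $\pm\alpha_i\in\mathbb R^N$. Let $v(\phi)$ be the normalized sum of these one or two vectors. Inspection of the corners gives $P_{\mathbf y}=r_{v(\phi)}P_{\mathbf x}$.

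Let $CF(H)$ be spanned over $\mathbb Z$ by the pairs $(\mathbf x,g)$ with $\bar g=P_{\mathbf x}$, and put
$$\partial(\mathbf x,g)=\sum_{\phi:\mathbf x\to\mathbf y}(\mathbf y,v(\phi)g).\tag{2}$$

**Proposition 2.1.** The map (2) is the Floer differential with canonical signs, up to a sign depending only on the parity of $\mathbf x$. Hence $\partial^2=0$, and $CF(H)$ computes $SFH$ with any coefficients, in each $\mathrm{Spin}^c$ structure.

*Proof.* Choose a complex structure on $\Sigma$ making the curves orthogonal. By [SW, J2], the differential counts empty embedded bigons and rectangles. Each has a unique holomorphic representative $u$ in the symmetric product, up to translation. Our orderings and orientations frame the two tori, and these framings induce Lie group Spin structures.

We use only the following formal properties of the construction of signs ([FOOO, Chapter 8], [S, §11], [AM, §3]).

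* It applies to linear Cauchy–Riemann operators on the strip with framed boundary conditions that are transverse at the ends.
* It assigns a two-element set to the linear data at each end. The two orientations of the determinant line give the two bijections between these sets.
* It is invariant under isomorphism and continuous in families.
* Rotating one frame at an end through a generator of $\pi_1SO(N)$, for $N\ge2$, exchanges the two elements.

The linear data at $\mathbf x$ are $\mathbb R^N\subset\mathbb C^N$ with its standard frame and $i\mathbb R^N$ with the frame $iP_{\mathbf x}$. As the matrix varies over $O(N)$, the two-element sets form a double cover. By the last property we may identify it with $\mathrm{Pin}(N)$.

For $P\in O(N)$ and a unit vector $v$, define a model operator as follows. On the $\alpha$-edge use $\mathbb R^N$ with its constant frame. On the $\beta$-edge start with the frame $iP$ and rotate the complex line $\mathbb Cv$ through a half turn, ending at $ir_vP$. Choose the direction that gives index one.

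This operator is a sum of rank one operators of indices $1,0,\dots,0$. It is therefore surjective, and its kernel is spanned by a nowhere vanishing section. Orient the kernel by a section that is a positive multiple of $v$ on the $\alpha$-edge. We obtain a bijection from the lifts of $P$ to the lifts of $r_vP$. It is continuous in $(P,v)$ and changes sign with $v$. Left multiplication by $v$ has the same two properties. So the two bijections agree up to a sign depending only on $\det P$.

It remains to deform the linearization at $u$ to the model for $(P_{\mathbf x},v(\phi))$, through surjective operators and with fixed end data. For a bigon, the linearization is already a sum of rank one operators of indices $1,0,\dots,0$. Rank one operators of a given index form a connected space, and the translation vector $\partial_su$ points along $v(\phi)$ on the $\alpha$-edge. This settles the bigon.

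For a rectangle, $u$ is an immersion; at the branch point one sees this using symmetric functions as coordinates. Take the holomorphic line subbundle spanned by $\partial_su$, and a complement compatible with the boundary conditions. In the two nonconstant coordinates the operator becomes triangular, with diagonal indices $1$ and $0$. Scale the off-diagonal entry to zero. The kernel remains $\mathbb R\,\partial_su$.

Along the $\alpha$-edge, $\partial_su$ lies in the open quadrant spanned by the directions of the two $\alpha$-sides. A rotation by less than $\pi/4$ therefore carries $v(\phi)$ to its direction. There is a corresponding rotation on the $\beta$-edge, and at each end multiplication by $i$ intertwines the two. Apply these rotations gradually to the frames. This preserves $P_{\mathbf x}$ and $P_{\mathbf y}$, and makes the splitting constant in both frames. We conclude as for a bigon. ∎

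## 3. Cutting and gluing with signs

### 3.1. Cut diagrams

A *cut diagram* is a balanced sutured diagram $H$ with a finite union $C$ of disjoint, co-oriented, properly embedded arcs. These are transverse to $\boldsymbol\alpha$ and disjoint from $\boldsymbol\beta$, and we require:

* **(D1)** Every component of $\Sigma\setminus(\boldsymbol\alpha\cup C)$ meets $\partial\Sigma$.
* **(D2)** Every component of $\Sigma\setminus(\boldsymbol\alpha\cup\boldsymbol\beta\cup C)$ missing $\partial\Sigma$ is a bigon or a quadrilateral.
* **(D3)** No $\alpha$-circle meets $C$ exactly once.

By (D1), a region as in (D2) that touches $C$ has sides $C,\alpha,\beta,\alpha$. Hence $H$ is nice. Cutting along $C$ gives a nice bordered diagram $H'$. Its boundary contains two copies of $C$, called $A$ (the positive side) and $B$.

### 3.2. The mod 2 theory

Consider a disjoint union of copies of $H'$, with $N$ $\beta$-circles in all. A generator has one point on each circle and at most one on each $\alpha$-arc. An *idempotent* is a set of $N$ $\alpha$-curves containing all the $\alpha$-circles. Each generator occupies an idempotent.

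A *half rectangle* is an embedded quadrilateral with one side on a boundary interval, two on $\alpha$-arcs and one on $\boldsymbol\beta$. The first side is its *chord*. Of its two corners on $\boldsymbol\beta$, one is initial and one is terminal. The chord and either corner determine the half rectangle. Of two half rectangles whose chords share an endpoint, the *deeper* is the one with the longer $\alpha$-side there.

Orient the boundary intervals so that chords run upward from the initial $\alpha$-side to the terminal one. Orient $C$ like $A$, so that $B$ has the opposite orientation.

A *strand diagram* $a:S\to S'$ between idempotents is a set of upward chords, called moving strands. They start on distinct arcs of $S$ and end on distinct arcs of $S'$. The remaining members of $S$ and $S'$ agree and are called *stationary*. Each end of a stationary arc is regarded as a horizontal strand. Strands $i\to j$ and $i'\to j'$ on one interval *cross* if $i<i'\le j'<j$. Resolving the crossing replaces them by $i\to j'$ and $i'\to j$.

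The product $a'a$ is the concatenation in which $a$ comes first. It is zero if two strands cross twice. It is also zero if a moving strand of $a$ arrives at one end of an arc and a moving strand of $a'$ leaves from the other end. The differential is the sum of the resolutions that create no double crossing.

Set $a\mathbf x=\mathbf y$ when the following conditions hold, and $a\mathbf x=0$ otherwise.

* The generator $\mathbf x$ occupies $S$, and each moving strand is the chord of a half rectangle with initial corner in $\mathbf x$.
* Replacing these corners by the terminal corners gives $\mathbf y$.
* No stationary point of $\mathbf x$ lies in a half rectangle. For two crossing moving strands, the corners of the inner half rectangle lie outside the outer one.

**Fact 3.1** ([LOT1, Chapters 3 and 8], [Z, Theorem 7.15]). Over $\mathbb F_2$, strand diagrams form a dg algebra. Generators form a dg module over it, with differential counting empty interior bigons and rectangles. The Leibniz rule holds separately for each total domain.

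Zarev assumes that the arc diagram is nondegenerate: no boundary circle of a component of $\Sigma\setminus(\boldsymbol\alpha\cup C)$ is made of $\alpha$-arcs and segments of $C$. This can fail for tangle diagrams, but Fact 3.1 reduces to his case. By (D1), a segment of such a circle can be joined to $\partial\Sigma$ by a new $\alpha$-arc. Run it straight through the adjacent row of quadrilaterals, and end it on a new short interval. This destroys the circle and preserves niceness. Then restrict to the idempotents that omit the new arcs.

### 3.3. Signs

Orient the $\alpha$-arcs like the circles they came from. A *frame* of an idempotent $S$ is a signed ordering, which identifies $\mathbb R^S$ with $\mathbb R^N$. For an end $h$ of an occupied arc, let $n_h$ be the signed basis vector pointing into the arc from $h$.

A strand diagram $a$ between framed idempotents gives $w_a\in O(N)$. It sends $n_i$ to $n_j$ for each moving strand $i\to j$, and fixes each stationary curve. Whenever the products are nonzero, $w_{a'a}=w_{a'}w_a$ and $P_{a\mathbf x}=w_aP_{\mathbf x}$.

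Take the pairs $(a,g)$ with $\bar g=w_a$, and define
$$(a',g')(a,g)=(a'a,g'g),\qquad (a,g)(\mathbf x,g')=(a\mathbf x,gg'),$$
$$d(a,g)=\sum_{a'}\Big(a',\ \frac{n_j-n_{j'}}{\sqrt2}\,g\Big).\tag{3}$$
The sum is over the allowed resolutions, and $j'<j$ are the ends of the two crossing strands. Define $\partial$ on generators by (2).

**Proposition 3.2.** These formulas define a dg category over $\mathbb Z$, whose objects are the framed idempotents, and a dg module over it.

*Proof.* Associativity follows from Fact 3.1.

To check $d$, first suppose that each arc has only one marked end, and order the occupied ends. Strand diagrams are then basis elements of the odd nilCoxeter dg algebra (compare [Kh]). This has odd generators $T_k$, with
$$T_k^2=0,\quad T_kT_{k+1}T_k=T_{k+1}T_kT_{k+1},\quad T_kT_l=-T_lT_k\ \ (|k-l|>1),\quad dT_k=1.$$
The differential preserves these relations. The vectors $(n_{k+1}-n_k)/\sqrt2$ satisfy the second and third relations, so they assign Pin lifts consistently to reduced words. By (1), deleting the $r$-th letter with sign $(-1)^{r-1}$ is left multiplication by the vector in (3). Thus $d^2=0$ and $d$ is a derivation. The general case embeds in this one by summing over the ends at which each horizontal strand can be placed, as in [LOT1, Chapter 3].

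To see that $\partial^2=0$, fix an idempotent. Erase the unoccupied arcs, and close up the others along bands attached to the boundary. This gives a nice balanced diagram with the same generators and polygons, so Proposition 2.1 applies.

It remains to prove
$$\partial(a\mathbf x)=(da)\mathbf x+(-1)^{|a|}a\,\partial\mathbf x.$$
Call the terms of these three expressions types I, II and III. Let $g,g'$ be the lifts attached to $a,\mathbf x$. By (1), each term has the form $(\mathbf z,vgg')$. For type I, $v=v(\phi)$. For type II, $v$ is the vector in (3). For type III, $v=w_av(\phi')$.

The generator $\mathbf z$ determines $r_v$, so it determines $v$ up to sign. For fixed $\mathbf z$ and total domain there is at most one term of each type. This is because the half rectangles are determined by $\mathbf x$ or by $\mathbf z$, and different crossings give non-proportional vectors. By Fact 3.1 there are then no terms or two. It suffices to compare one coordinate of their vectors.

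*Types I and III.* Take an $\alpha$-side of $\phi'$. If it lies on a stationary curve, equality of domains shows that it is also a side of $\phi$, with the same direction. Otherwise it joins the initial corners of two half rectangles with the same chord $i\to j$, and a side of $\phi$ joins their terminal corners. Both sides point inward exactly when the second half rectangle is deeper. In either case the vectors agree.

*Types I and II.* Let the resolved strands be $i\to j$ and $i'\to j'$. Since $a\mathbf x\ne0$, the point of $\mathbf x$ on the arc at $i'$ lies outside the half rectangle with chord $[i,j]$. So the half rectangle with chord $[i',j]$ is deeper. Hence the side of $\phi$ at $j$ has direction $+n_j$, and the vectors agree.

*Types II and III.* Write $\mathbf z=a\mathbf x'$. The point of $\mathbf z$ on the arc at $j'$ lies outside the half rectangle with chord $[i,j]$ starting at $\mathbf x'$. So the half rectangle with chord $[i,j']$ starting at $\mathbf x$ is deeper. Hence the side of $\phi'$ at $i$ has direction $-n_i$, which $w_a$ sends to $-n_j$. The two terms cancel. ∎

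### 3.4. Gluing

Let $n\ge1$, and suppose that every $\alpha$-circle has intersection number $0$ mod $n$ with $C$. Take copies of $H'$, called sheets, indexed by $k\in\mathbb Z/n$. For $\epsilon\in\{0,1\}$, glue $B_k$ to $A_{k+\epsilon}$ to obtain $H_n^\epsilon$. Thus $H_n^0$ is $n$ copies of $H$, and $H_n^1$ is the cyclic cover dual to $C$.

An *$\epsilon$-idempotent* contains exactly one piece of each $\alpha$-circle of $H_n^\epsilon$. We frame it by labelling these circles with $\boldsymbol\alpha\times\mathbb Z/n$. The copy in sheet $k$ of a piece $\kappa$ of $e\in\boldsymbol\alpha$ receives the label
$$(e,k)\ \text{ if }\epsilon=0,\qquad (e,k+\lambda(\kappa))\ \text{ if }\epsilon=1.$$
Here $\lambda$ is any $\mathbb Z/n$-valued function with $\lambda(B\text{-arc at }h)=\lambda(A\text{-arc at }h)+1$ for all $h\in\boldsymbol\alpha\cap C$. The generator $\sigma$ of $\mathbb Z/n$ acts by shifting the sheets and applying the corresponding automorphism of the Clifford algebra.

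At a glued point $h$, let $\nu_h$ be the signed basis vector pointing from the $B$ side to the $A$ side. Take $h<h'$ on one glued interval and on distinct circles of $H_n^\epsilon$. Consider the diagram with moving strands $h\to h'$ on the $A$ side and $h'\to h$ on the $B$ side, and give it the lift
$$v_{hh'}=(\nu_{h'}-\nu_h)/\sqrt2.$$
Let $\tau_\epsilon$ be the sum of all such elements between $\epsilon$-idempotents. It is odd and $\sigma$-invariant.

**Lemma 3.3.** We have $d\tau_\epsilon+\tau_\epsilon^2=0$. The generators occupying $\epsilon$-idempotents, with differential $\partial+\tau_\epsilon$, form the complex $CF(H_n^\epsilon)$.

*Proof.* Consider a product of two terms of $\tau_\epsilon$. Suppose first that they involve four distinct circles. If their chords interleave, there is a double crossing on one of the two sides, in either order. Otherwise the two orders give the same diagram, and they cancel because the vectors are orthogonal. If the terms involve one circle at different points, the product is zero by definition.

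There remain chords $[i,h]$ and $[h,j]$ on three distinct circles. These products correspond bijectively to the resolutions at $h$ of the term with chord $[i,j]$. Put $x=v_{ih}$ and $y=v_{hj}$, so that $v_{ij}=x+y$ and $xy+yx=-1$. If the $A$-arc at $h$ is occupied, the resolution has lift $y(x+y)$ and the product has lift $xy$. If the $B$-arc is occupied, the lifts are $x(x+y)$ and $yx$. Both sums vanish.

By (D1), an embedded bigon misses the glued intervals, and an embedded rectangle meets them in at most one segment. Also by (D1), half rectangles at different intervals cannot overlap. So the empty polygons of $H_n^\epsilon$ are the interior ones and the unions of two half rectangles counted by $\tau_\epsilon$. For the latter, $v(\phi)=v_{hh'}$. ∎

## 4. The integral self-pairing theorem

Call a cut diagram *closable* if each $\alpha$-circle either misses $C$ or meets it twice with opposite signs.

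A nice tangle diagram $\mathcal H$ gives such a diagram. Glue it to itself, remove neighbourhoods of the basepoints and of the two closed-up $\mathbf z$-arcs, and let $C$ be the image of $\partial\mathcal H$. By the topological part of the proof of [PV2, Theorem 3.1], applied to $\mathcal T^n$, the diagram $H_n^1$ represents the sutured exterior of $T_0^n$. We prove Theorem A(1) for all closable cut diagrams.

Let $E$ be the set of circles meeting $C$. For each $S\subset E$, frame the $A$-arcs of $S$ and the $B$-arcs of $E\setminus S$ so that together they give a positively oriented frame of $\mathbb R^E$. This is possible because frames are signed. Choose a lift $\eta_S\in\mathrm{Spin}(|E|)$ of the change from this frame to a fixed ordering of $E$.

Let $\mathcal A$ and $\mathcal B$ be the signed strands algebras of $A$ and $B$, with these frames. Let $\mathcal M$ be the signed module of $H'$, framed in three blocks: circles, $A$-arcs and $B$-arcs. The Clifford algebra of an orthogonal sum is the graded tensor product of the Clifford algebras. So $\mathcal M$ is a dg $\mathcal A\otimes\mathcal B$-module.

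Conjugating by the $\eta_S$ turns the gluing element for $n=1$ into $\tau\in\mathcal A\otimes\mathcal B$ with $d\tau+\tau^2=0$. Define
$$\mathcal C=\bigoplus_{S\subset E}1^{\mathcal B}_{E\setminus S}\mathcal M\otimes 1_S\mathcal A,\qquad \partial_{\mathcal C}=\partial\otimes1+1\otimes d+\tau.$$
The $\mathcal B$-part of $\tau$ acts on $\mathcal M$, and its $\mathcal A$-part multiplies the second factor on the left. Then $\mathcal C$ is a dg bimodule, with $\mathcal A$ acting on the left of $\mathcal M$ and on the right of the second factor.

Mod 2, this structure counts interior polygons, single half rectangles at $B$ which output their chords, and sets of half rectangles at $A$. These are the three kinds of domain listed in the proof of [PV2, Theorem 3.1]. Thus $\mathcal C\otimes\mathbb F_2$ is the dg bimodule associated with $\widetilde{CT}(\mathcal H)$, with left and right exchanged by our product convention.

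**Proof of Theorem A(1).** The complex $CC_n$ is the cyclic tensor product, over the idempotents, of $n$ copies of $\mathcal C\otimes T(\mathcal A[1])$. Here $T$ denotes the tensor algebra, and the differential is the bar differential. This complex projects equivariantly onto the underived cyclic tensor product of $n$ copies of $\mathcal C$ over $\mathcal A$.

We claim that the projection is a quasi-isomorphism. Filter $\mathcal M$ by the subgroups annihilated by all elements of $\mathcal B$ of length at least $j$. This is a finite filtration by dg $\mathcal A$-submodules with torsion-free quotients, and $\tau$ lowers it. So $\mathcal C$ has a finite filtration whose quotients are sums of bimodules $\mathcal N\otimes1_S\mathcal A$. For a cyclic sequence of such bimodules, the projection is a tensor product of the standard homotopy equivalences
$$1_S\mathcal A\otimes T(\mathcal A[1])\otimes\mathcal N\longrightarrow1_S\mathcal N.$$
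This proves the claim.

The underived product is the part of $\mathcal M^{\otimes n}$ in which $B_k$ and $A_{k+1}$ have complementary occupied sets. Its differential is $\partial+\sum_k\tau^{(k)}$, where $\tau^{(k)}$ is $\tau$ acting at $A_{k+1}$ and $B_k$.

The number $\ell$ of occupied $A$-arcs is the same in every sheet, and we treat each $\ell$ separately. Label the circles glued from $B_k$ and $A_{k+1}$ as follows. The first $\ell$ receive the coordinates of the block $A_{k+1}$, and the rest receive those of $B_k$. This labelling is equivariant.

The change of frame is then the product of one $\eta_S$ for each $k$. These elements are even and have orthogonal supports, so their product is compatible with rotation. It carries $\sum_k\tau^{(k)}$ to $\tau_1$. By Lemma 3.3, the underived product is equivariantly isomorphic to $CF(H_n^1)$. Proposition 2.1 finishes the proof. ∎

## 5. Comparing the two gluings

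Now let $p$ be an odd prime, $G=\mathbb Z/p$ and $\mathbb F=\mathbb F_p$. Let $(H,C)$ be any cut diagram in which each $\alpha$-circle has intersection number $0$ mod $p$ with $C$. It need not be closable.

### 5.1. Tate cohomology

Let $W$ be the standard 2-periodic free resolution for $G$, and let $X$ be a complex of $\mathbb FG$-modules. Then $\prod_{j\ge0}\mathrm{Hom}_G(W_j,X)$ is a complex over $\mathbb F[[t]]$, where $t$ is the periodicity operator. Let $\mathbb T(X)$ be its cohomology with $t$ inverted. Thus $\mathbb T(\mathbb F)$ has dimension two over $\mathbb F((t))$.

The functor $\mathbb T$ has cup products and long exact sequences, and it inverts quasi-isomorphisms. For finite-dimensional $X$ we also use three standard facts.

* **(T1)** If $X$ is free over $\mathbb FG$, then $\mathbb T(X)=0$. The complex is defined over $\mathbb F[t^{\pm1}]$, so its rank may be computed over $\mathbb F((t^{-1}))$. There the leading differential is that of the complete resolution, which is acyclic on free modules.
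* **(T2)** We have $\dim\mathbb T(X)\le2\dim H(X)$. Indeed, the reduction mod $t$ is the cone of $\sigma-1$.
* **(T3)** For a complex $V$ of vector spaces, $\mathbb T(V^{\otimes p})\cong H(V)\otimes\mathbb T(\mathbb F)$. Replace $V$ by $H(V)$ and apply (T1) to the nonconstant basis tensors.

### 5.2. The complex of morphisms

Put $P=\boldsymbol\alpha\cap C$. Call the $2p$ copies $A_k,B_k$ of $C$ *slots*. For a strand diagram, let $a_k$ and $b_k$ be the sums of its chords in $A_k$ and $B_k$, viewed as nonnegative 1-chains on $C$.

Let $U$ be spanned by the signed strand diagrams from a $0$-idempotent to a $1$-idempotent that satisfy
$$\sum_ka_k=\sum_kb_k.\tag{4}$$
By Lemma 3.3, it is a $G$-complex with differential
$$Du=du+\tau_1u-(-1)^{|u|}u\tau_0.$$
The module action gives an equivariant chain map
$$U\otimes CF(H_p^0)\longrightarrow CF(H_p^1).\tag{5}$$

A diagram *uses* $h\in P$ if a moving strand starts or ends at $h$ in some slot. Every term of $Du$ uses all the points that $u$ uses. This is clear for resolutions. After multiplication by a term of $\tau_\epsilon$, both endpoints of its chord are used, and the other starts and ends are unchanged.

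Hence the diagrams using two points of a single $\alpha$-circle of $H$ span a subcomplex $K\subset U$.

**Lemma 5.1.** We have $\mathbb T(K\otimes\mathbb F)=0$.

*Proof.* By (T1), it suffices to show that no diagram in $K$ is fixed by $G$. In a fixed diagram, (4) gives $a_0=b_0$. Strands in $A_0$ and $B_0$ run in opposite directions. So, in these two slots together, equally many strands start and end at each point. Every used point is therefore a start in sheet $0$. But each circle has only one initially occupied arc in that sheet, and at most one strand starts from it. ∎

### 5.3. Forgetting how the arcs are connected

In the *free model* we replace $\boldsymbol\alpha$ by disjoint short arcs, one through each point of $P$. These play the role of the circles, and after cutting each piece has one marked end. The definitions of $\tau_0,\tau_1$ and $U$, and the equation $d\tau_\epsilon+\tau_\epsilon^2=0$, involve no $\beta$-curves. They therefore make sense in this model.

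Take $\lambda=0$ on $A$-arcs and $\lambda=1$ on $B$-arcs. The frame space then has a basis $\nu_{h,k}$ with $h\in P$ and $k\in G$.

A *core* is a basis element $c=(a,g)$ of the complex $U$ for the free model on a subset $I\subset P$, such that every point of $I$ is used. We include the empty core $c_\emptyset=(\emptyset,1)$.

For a circle $e$, the cyclic shift of the coordinates $(e,k)$ has a unique Pin lift $z_e$ with $z_e^p=1$, since $p$ is odd. This lift is even and $G$-invariant.

Define $\Phi(c)\in U/K$ as follows. If two points of $I$ lie on one circle, put $\Phi(c)=0$. Otherwise, complete $c$ to a diagram by these rules.

* On a circle $e$ through $h\in I$, occupy the arcs adjacent to $h$ as $c$ does. Put $\lambda_e=\lambda(A\text{-arc at }h)$.
* On each other circle $e$, choose one piece $\kappa$ and make it stationary in every sheet. Put $\lambda_e=\lambda(\kappa)$.

Give the completed diagram the lift $\big(\prod_ez_e^{\lambda_e}\big)g$. Here $\nu_{h,k}$ is identified with $\pm(e,k)$, with the sign pointing to the $A$ side at $h$. By our choice of frames, this element covers the required isometry. Let $\Phi(c)$ be the sum over all choices of pieces.

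**Lemma 5.2.** The span of the cores has a differential, depending only on $(C,P)$, for which $\Phi$ is an equivariant chain map.

*Proof.* A resolution or multiplication in $D\Phi(c)$ involves points of $I$ and at most two new points. At each new point it prescribes whether the $A$-arcs or the $B$-arcs are occupied. Performing the same operation in the free model gives a core $c'$, or zero.

If two of these points lie on one circle, the term lies in $K$, and also $\Phi(c')=0$. Otherwise the operation can vanish only through a double crossing. A strand that remains horizontal is never part of a double crossing, so the other stationary arcs have no effect. The terms therefore add up to the diagrams of $\Phi(c')$.

Their lifts agree as well. The factors $z_e$ of uninvolved circles commute with the vectors in the operation. On an involved circle, the target frame differs from that of the free model by the shift $\lambda(A\text{-arc at }h)$. By (1), the corresponding power of $z_e$ intertwines the two vectors.

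Thus $D\Phi(c)=\sum\Phi(c')$, with a list of cores $c'$ that depends only on $c$ and $(C,P)$. For the free model itself, $K=0$ and $\Phi$ is injective. Hence $c\mapsto\sum c'$ squares to zero. Equivariance follows from the invariance of the $z_e$. ∎

For the rest of §5 we regard the cores as spanning a subcomplex of the free model.

### 5.4. An integer grading

For a 1-chain $X$ on $C$, let $m(X,h)$ be the average of its multiplicities on the two sides of $h$, extended linearly in $h$. The form $\langle X,X'\rangle=m(X',\partial X)$ is skew-symmetric, by summation by parts.

Consider the diagram in one slot, with support $X$ and initially occupied set $S$. Following [LOT1, §3.3], put
$$\iota=\#\{\text{crossings}\}-m(X,S).$$
A horizontal strand contributes equally to both terms. Also $\langle X,X\rangle=0$, so $\iota$ is unchanged by time reversal. A single chord has $\iota=-\frac12$, and a resolution lowers $\iota$ by one.

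When a diagram with support $X$ is followed by one with support $X'$, the values of $\iota$ add with a correction. This is $+\langle X,X'\rangle$ in an $A$-slot and $-\langle X,X'\rangle$ in a $B$-slot, because the occupied set changes by $\pm\partial X$.

Put $(X_0,X_1,\dots,X_{2p-1})=(a_0,-b_0,a_1,-b_1,\dots)$, and define
$$\deg u=\sum_{i<j}\langle X_i,X_j\rangle-\sum_{\text{slots}}\iota.$$
The $X_i$ sum to zero by (4), so the first sum is invariant under cyclic rotation.

Right multiplication by a term of $\tau_0$ with chord $\rho$ at $(A_k,B_k)$ changes the first sum by $\langle\rho,a_k-b_k\rangle$. It changes the second by $\langle\rho,a_k-b_k\rangle-1$. For left multiplication by a term of $\tau_1$ at $(B_{k-1},A_k)$, the changes are $\langle a_k-b_{k-1},\rho\rangle$ and $\langle a_k-b_{k-1},\rho\rangle-1$. Hence $D$ raises $\deg$ by one.

Let $L$ be the span of the cores $(a,g)$ whose degree is an integer congruent to $|g|$ mod 2. It is a direct summand of the complex of cores, and a bounded $\mathbb Z$-graded $G$-complex containing $c_\emptyset$.

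### 5.5. A symmetry

Move the diagram in $A_k$ to $B_k$ and the diagram in $B_k$ to $A_{k+1}$, reversing time in both. This exchanges the two gluing conditions and exchanges initial and final idempotents. It therefore takes a diagram $a$ of the free complex $U$ to another such diagram $a^*$.

Let $z=\prod_{h\in P}z_h$. A strand $h\to h'$ sends $\nu_{h,k}$ to $\nu_{h',k}$ if it lies in $A_k$, and to $\nu_{h',k+1}$ if it lies in $B_k$. So $w_{a^*}=\bar z\,w_a^{-1}$, and we may define
$$\omega_0(a,g)=(a^*,zg^{-1}).$$
This map commutes with $G$ and preserves degree and parity. At an unused point $h$ it exchanges the two states, together with their lifts $1$ and $z_h$. Thus it preserves $L$. On a core it is given by the same formula, with $z$ replaced by $z_I=\prod_{h\in I}z_h$.

Since $v^{-1}=v$ for a unit vector, we have
$$\omega_0(\tau_1u)=\omega_0(u)\tau_0,\qquad\omega_0(u\tau_0)=\tau_1\omega_0(u),\qquad\omega_0(du)=-(-1)^{|u|}d\omega_0(u).$$
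In the last identity, $(-1)^{|u|}$ comes from moving the vector in (3) past $g^{-1}$ by (1). The other sign arises because $n_h=\nu_h$ on the $A$ side and $n_h=-\nu_h$ on the $B$ side.

Consequently $\omega_0Du=-(-1)^{|u|}D\omega_0u$. So the formula
$$\omega(u)=(-1)^{j(j+1)/2}\,\omega_0(u),\qquad j=\deg u,$$
defines an automorphism of the $G$-complex $L$.

### 5.6. The unit survives

**Proposition 5.3.** The map $L\to\mathbb Z$ taking the coefficient of $c_\emptyset$ is surjective on integral Tate hypercohomology $\widehat H^0(G;-)$.

*Proof.* Filter $L$ by the total length of the strands. The map in question is the projection onto the length zero quotient. We will show that $\omega$ acts on $\widehat H^j(G;\operatorname{gr}L)$ by $(-1)^j$. These groups are $\mathbb F_p$-vector spaces. The differentials in the spectral sequence of the filtration raise $j$ by one and commute with $\omega$. Since $p$ is odd, they must then vanish, which proves the proposition.

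The differential of $\operatorname{gr}L$ only resolves crossings, so $\operatorname{gr}L$ splits according to the supports $(a_k,b_k)_{k\in G}$. The group permutes these summands freely, except for those with constant $a_k$ and constant $b_k$. By (4), the exceptions are the summands $L_J$ in which every slot has the same support $J$. Only these contribute to Tate cohomology, and $\omega$ preserves each of them.

*Case 1: $J$ has multiplicity at least two somewhere.* We show that $L_J$ is acyclic. Filter it by the number of moving strands, and then by the number of crossings between moving strands outside $A_0$. The remaining differential resolves crossings between moving strands in $A_0$, and it fixes their sets of starts and ends.

On an interval where $J$ reaches multiplicity two, let $i'$ be the first point at which it does so. Let $i$ be the preceding start in $A_0$. Then $i'$ is a start, and there is no end in $(i,i']$. So exchanging the targets of $i$ and $i'$ always gives upward moving strands.

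After erasing horizontal strands, the complex is thus closed under right multiplication by the nilCoxeter generator $T$ for these two consecutive starts. Since $dT=1$, the map $u\mapsto(-1)^{|u|}uT$ is a contraction.

*Case 2: $J$ is a union of $\ell$ disjoint intervals, with $r$ points of $P$ in their interiors.* Let $c_J$ be the core with one strand along each interval in each slot. It has degree $p\ell$.

At an interior point $h$, no slot changes its occupancy. The two gluing conditions then force either all the $A$-arcs at $h$ or all the $B$-arcs at $h$ to be occupied. So a core of $L_J$ is specified by a set of slots for each interior point $h$, namely the slots where the strand is broken at $h$. Each such set consists only of $A$-slots or only of $B$-slots.

Let $\delta_{h,s}$ be the part of $d$ that breaks the strand at $h$ in slot $s$. These operators anticommute, because $d^2=0$. Hence $L_J$ is a shift of the tensor product of $r$ copies of the complex
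$$\Lambda[\delta_{A_k},\delta_{B_k}:k\in G]\big/(\delta_{A_k}\delta_{B_l}:k,l\in G).$$
Its differential is multiplication by $\delta_A+\delta_B$, where $\delta_A=\sum_k\delta_{A_k}$ and $\delta_B=\sum_k\delta_{B_k}$.

This is the augmented cochain complex of two disjoint simplices. Its cohomology is $\mathbb Z$ in degree one, generated by $[\delta_A]=-[\delta_B]$. Thus $H(L_J)=\mathbb Z$ in degree $p\ell+r$, generated by $\prod_h\delta_{h,A}\,c_J$. The group $G$ acts trivially on it, since $p$ is odd.

To compute $\omega$, write $c_J=(a,g)$, with $I$ the set of endpoints of the intervals. The permutation $\bar g$ consists of $\ell$ cycles of length $2p$, and $\bar g^2=\bar z_I$. In particular $|g|\equiv p\ell$, so $c_J$ does lie in $L$.

Write $g^2=\varepsilon z_I$ with $\varepsilon=\pm1$. The permutation $\bar g^p$ is a product of $p\ell$ disjoint transpositions, so $g^p$ is, up to sign, a product of $p\ell$ orthonormal vectors. Therefore
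$$\varepsilon=g^{2p}=(-1)^{p\ell(p\ell-1)/2}.$$
Since $z_Ig^{-1}=\varepsilon g$, we obtain
$$\omega(c_J)=(-1)^{p\ell(p\ell+1)/2+p\ell(p\ell-1)/2}\,c_J=(-1)^{p\ell}c_J.$$

Finally, $\omega$ commutes with $d$ and permutes the cores up to sign, so it exchanges $\delta_{h,A}$ and $\delta_{h,B}$. It therefore acts on $H(L_J)$ by $(-1)^{p\ell+r}$. The group
$$\widehat H^j(G;L_J)=\widehat H^{j-p\ell-r}(G;\mathbb Z)$$
vanishes unless $j\equiv p\ell+r$ mod 2. So $\omega$ acts on it by $(-1)^j$, as claimed. ∎

Let $U_+\subset U$ be the subcomplex spanned by diagrams of positive length. It contains $K$. Put $\mathbf 1=\Phi(c_\emptyset)$. This is the sum, with invariant lifts, of the identity diagrams of the idempotents that are the same in every sheet.

**Corollary 5.4.** There is a class $f\in\mathbb T(U\otimes\mathbb F)$ whose image in $\mathbb T((U/U_+)\otimes\mathbb F)$ is the class of $\mathbf 1$.

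*Proof.* By Proposition 5.3 and periodicity, there is a class in $\mathbb T(L\otimes\mathbb F)$ mapping to $1\in\mathbb T(\mathbb F)$. Apply $\Phi$, and lift from $U/K$ to $U$ by Lemma 5.1. ∎

## 6. Localization

All coefficients are now in $\mathbb F$.

**Theorem 6.1.** Let $(H,C)$ be a cut diagram as in §5, and let $\widetilde{\mathfrak s}$ be an invariant relative $\mathrm{Spin}^c$ structure on the cover. Then
$$\mathbb T(CF(H_p^1,\widetilde{\mathfrak s}))\cong\bigoplus_{\pi^*\mathfrak s=\widetilde{\mathfrak s}}SFH(H,\mathfrak s)\otimes\mathbb T(\mathbb F).$$

*Proof.* Clifford multiplication identifies $CF(H_p^0)$ with $CF(H)^{\otimes p}$, including the cyclic action. Put
$$V^0=\bigoplus_{\pi^*\mathfrak s=\widetilde{\mathfrak s}}CF(H,\mathfrak s)^{\otimes p},\qquad V^1=CF(H_p^1,\widetilde{\mathfrak s}).$$
Restricting and projecting (5) gives an equivariant chain map $U\otimes V^0\to V^1$. Cup product with $f$ then gives a map $\mathbb T(V^0)\to\mathbb T(V^1)$. By (T3), it suffices to show that this is an isomorphism.

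A generator of either complex projects to a 0-chain on $\boldsymbol\alpha\cap\boldsymbol\beta$ in $H$. Declare one such chain greater than another if a nonzero nonnegative domain of $H$ leads from the first to the second. By admissibility this is a strict partial order. A linear extension of it gives finite $G$-invariant filtrations on $V^0$ and $V^1$.

Both differentials strictly lower the filtration. So does the action of $U_+$: by (4), the projected half rectangles have no boundary along $C$, and so form a nonzero nonnegative domain of $H$. By Corollary 5.4, the induced map on the Tate cohomology of the associated graded complexes is therefore multiplication by $\mathbf 1$.

This map matches some of the generators of $V^0$ with generators of $V^1$, up to sign, and kills the others. On both sides, the $G$-fixed generators are the preimages of generators $\mathbf x$ of $H$. Pulling back the defining vector field shows that $\mathfrak s(\pi^{-1}\mathbf x)=\pi^*\mathfrak s(\mathbf x)$. Hence the map is a bijection on fixed generators. Its kernel and cokernel are thus free over $\mathbb FG$. Now (T1) and the five lemma finish the proof. ∎

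Non-invariant $\mathrm{Spin}^c$ structures are permuted freely and contribute nothing to $\mathbb T$. So Theorem 6.1 and Theorem A(1) prove **Theorem A(2)**. For Theorem B we need enough cut diagrams.

**Lemma 6.2.** Every balanced sutured manifold $(M,\gamma)$ with a class $\xi\in H^1(M;\mathbb Z/p)$ has a cut diagram in which $C$ is dual mod $p$ to $\xi|_\Sigma$.

*Proof.* Start with any Heegaard diagram, and let $M_0\subset M$ be obtained by attaching only the $\beta$-handles. Then $M$ is obtained from $M_0$ by attaching 2-handles along curves $\mu$ in $R=R_-(M_0)$. Every component of $R\setminus\mu$ meets $\partial R$.

The manifold $M_0$ is a union of handlebodies. So $\xi|_{M_0}$ lifts to an integral class, dual to a union $F$ of co-oriented discs. By finger moves across the sutures, arrange that each component of $\partial F$ meets the sutures and that:

> $(*)$ every component of $(\partial F\cap R)\setminus\mu$ has an end on $\partial R$.

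To achieve $(*)$, suppose that some segment violates it. Join such a segment to $\partial R$ by a path in $R\setminus\mu$ that meets no other violating segment. If the path meets a good segment, reroute it alongside that segment to $\partial R$. A finger move along the resulting path reduces the number of violating segments.

Choose disjoint arcs in $F$, with ends on $(\partial F\cap R)\setminus\mu$, which cut $F$ into discs that each meet $R_+$ in one arc. Remove from $M_0$ a regular neighbourhood of $R$ and these arcs. In the remaining sutured manifold $M_1$, the surface $F$ has become a union of product discs.

Decompose along these discs, take a Heegaard diagram of the result [J1, §2], and reglue. This gives a diagram of $M_1$, not necessarily balanced. In it, $C=F\cap\Sigma$ is a union of arcs disjoint from all the curves. Add $\mu$ and the meridians of the removed arcs as further $\alpha$-circles. The result is a diagram of $M$, with $C$ dual to $\xi|_\Sigma$ and disjoint from $\boldsymbol\beta$.

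Compressing $\Sigma$ along the $\alpha$-circles other than $\mu$ recovers $R$ and turns $C$ into $\partial F\cap R$. The components of $\Sigma\setminus(\boldsymbol\alpha\cup C)$ thus correspond to those of $R\setminus(\mu\cup\partial F)$. By $(*)$, condition (D1) holds and the arc diagram is nondegenerate. Every component of $\Sigma\setminus(\boldsymbol\beta\cup C)$ also meets $\partial\Sigma$.

The cut-open diagram is therefore a bordered sutured diagram. By [Z, §4], it can be made nice by Heegaard moves in its interior. These moves preserve (D1) and give (D2). Finally, $\xi$ vanishes on each $\alpha$-circle. This gives intersection number $0$ mod $p$ with $C$, and hence (D3). ∎

**Proof of Theorem B.** For deck group $\mathbb Z/p$, apply Lemma 6.2 to the class of the cover and take $\widetilde H=H_p^1$. Theorem 6.1 gives the isomorphism, and (T2) gives the inequality. If $\widetilde{\mathfrak s}$ is not invariant, the sum is empty. A regular cover whose deck group is a $p$-group is a tower of regular $\mathbb Z/p$-covers, and the inequalities compose. ∎

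**Proof of Corollary C.** Apply Theorem B to the exteriors.

In part 1, the two meridional sutures lift to two meridional sutures. The Alexander grading is half the evaluation of the relative first Chern class on the Seifert surface. That surface lifts homeomorphically, so $\pi^*$ preserves the grading.

Part 2 is immediate.

In part 3 there are $2q$ meridional sutures upstairs, and each additional pair doubles the rank [J3, §9]. The exterior of $\widetilde K$ has $H_2=0$, so there is no choice of orientation system in that statement. ∎
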